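\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{teo}{Theorem}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{dhef}[teo]{Definition}

\def\R{\mathbb{R}}
\def\Om{\Omega}
\def\eps{\varepsilon}
\def\PP{\mathcal{P}}
\def\EE{\mathcal{E}}
\def\LL{\mathcal{L}}
\newcommand{\step}[1]{\par\smallskip\noindent{\it $\bullet$ #1}}

\title{The cube has the lowest principal frequency\\ among convex hexahedra of given volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the cube is the unique minimizer of the first Dirichlet eigenvalue among convex polyhedra in $\R^3$ with a given volume and at most six faces. This is a three-dimensional counterpart of the P\'olya--Szeg\H{o} inequality for polygons. It follows from a lower bound for the eigenvalue of any convex polyhedron in terms of its volume and number of faces. The proof rests on a sharp estimate for a mixed eigenvalue of convex cells, obtained by slicing them and by deforming the slices through inner parallel sets.
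\end{abstract}

\noindent{\small{\it 2020MSC\/}: 35P15, 49Q10, 52B60.}

\section{Introduction}

Let $\Om$ be a bounded domain in the plane or in space. Its {\it principal frequency} is the first eigenvalue of the Dirichlet Laplacian,
$$\lambda_1(\Om)=\min_{0\ne f\in H^1_0(\Om)}\frac{\int_\Om|\nabla f|^2}{\int_\Om f^2}\,.$$
P\'olya and Szeg\H{o} \cite{PS} conjectured that, for a given area and number of sides, the regular polygon minimizes $\lambda_1$ and maximizes the torsional rigidity. Using web functions and inner parallel sets, Fragal\`a, Gazzola and Lamboley \cite{FGL} proved the inequality for the $p$-torsion of convex polygons which are far enough from the regular one. They also asked for sharp inequalities in higher dimensions and for the principal frequency. Both planar conjectures are now theorems: see Wang \cite{Wa}, Bogosel, Bucur and Fragal\`a \cite{BBF2} for the torsion, and Li \cite{Li} for the eigenvalue.

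This paper concerns the corresponding problem in space:
\begin{equation}\label{problem}
\min\big\{\lambda_1(\Om)\ :\ \Om\subset\R^3\hbox{ convex polyhedron with at most $N$ faces},\ |\Om|=1\big\}.
\end{equation}
Steiner symmetrization solves it for $N=4$, but in general creates new faces when $N\ge5$. With surface area in place of $\lambda_1$, the cube and the regular dodecahedron are optimal for $N=6$ and $N=12$, see Fejes T\'oth \cite{FT}. For $\lambda_1$, D\'iaz-Avalos and Laurain \cite{DL} found Platonic solids among the numerical minimizers, and Osting and Viator \cite{OV} studied the local optimality of the cube. We know of no $N\ge5$ for which \eqref{problem} has been solved. We solve it here for $N=6$, with no restriction on the combinatorial type or on the distance from the cube.

The outer scheme of the proof comes from earlier work. We attach a convex cell to each face by the weighted partition of \cite{BBF1,BBF2}, which was inspired by Solynin and Zalgaller \cite{SZ}, and we impose Neumann conditions on the cuts. As in \cite{FT}, we then reduce to cones over right triangles and conclude by Euler's formula.

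The main difficulty is the estimate for a single cell. The planar eigenvalue comparisons in \cite{Wa,Li} use conformal maps, which are not available in space. Instead, we use a Riccati argument in the spirit of Hersch \cite{He} to pass to Robin problems on the slices parallel to the face. We estimate these by shrinking each slice through its inner parallel sets with respect to a triangle, while one side moves at a higher speed. This leads to a system of three ordinary differential equations, which loses nothing for the cube. The numerical constants in the proof come only from evaluating elementary functions.

We state the results in Section \ref{results}, collect the geometric tools in Section \ref{geom}, and give the proofs in Section \ref{proofs}. Section \ref{open} lists some questions that we leave unanswered.

\section{Results}\label{results}

Let $\PP_N$ be the class of bounded open convex polyhedra in $\R^3$ with at most $N$ faces.

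\begin{teo}\label{cube}
It holds
$$\forall\,\Om\in\PP_6,\qquad \lambda_1(\Om)\,|\Om|^{2/3}\ge3\pi^2,$$
with equality if and only if $\Om$ is a cube.
\end{teo}

This is the case $N=6$ of the following inequality.

\begin{teo}\label{allN}
For every $N\ge4$,
\begin{equation}\label{eqN}
\forall\,\Om\in\PP_N,\qquad \lambda_1(\Om)^{3/2}|\Om|\ge(3\pi^2)^{3/2}\Big[1+(6-N)\Big(\frac1\pi-\frac14\Big)\Big].
\end{equation}
Equality holds if and only if $N=6$ and $\Om$ is a cube.
\end{teo}

Both theorems are deduced from an estimate for a mixed problem. We write points of $\R^3$ as $(x,y,z)$.

\begin{dhef}
Given a convex polygon $B\subset\R^2$, let $C(B)$ be the cone generated by $B\times\{1\}$, and let $\omega(B)$ be its solid angle. A {\it $B$-cell} is a nonempty bounded open convex polyhedron $Q$ such that
$$\big(Q+C(B)\big)\cap\{z<0\}=Q.$$
We denote by $\mu(Q)$ the first eigenvalue of the Laplacian in $Q$, with Dirichlet condition on $\{z=0\}$ and Neumann condition on the other faces. We set
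$$G(B):=\frac{48}{(3\pi^2)^{3/2}}\,\inf\big\{\mu(Q)^{3/2}|Q|\ :\ Q\hbox{ is a $B$-cell}\big\}.$$
\end{dhef}

The function $G$ is invariant under rotations and reflections fixing the origin. The factor $48$ is the number of tetrahedra into which a cube is cut by its planes of symmetry. Throughout the paper,
$$a:=\frac{30\sqrt3}{\pi^2}\approx5.264803,\qquad b:=a-\frac{48}{\pi^2}\approx0.401386,\qquad c:=\frac{12-5\sqrt3}{\pi}-1\approx0.063074,$$
so that
\begin{equation}\label{abc}
\frac{\pi}{12}\,a-\frac\pi4\,b-c=1 .
\end{equation}

\begin{teo}\label{cells}
For every convex polygon $B$ with $k$ sides,
\begin{equation}\label{eqcells}
G(B)\ge a\,\omega(B)-2\pi b-2ck .
\end{equation}
The inequality is strict unless $B$ is a square of side $2$ centered at the origin.
\end{teo}

For that square equality holds, as shown by the pyramid joining the center of a cube to one of its faces.

\section{Geometric preliminaries}\label{geom}

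We begin with the partition of a polyhedron into cells.

\begin{prop}\label{partition}
Let $\Om$ be a convex polyhedron with outer unit normals $\nu_i$. There are numbers $h_i>0$ with the following property. Let $\Om^h=\{X:X\cdot\nu_i<h_i\ \forall i\}$, and write the cone over the face of $\Om^h$ with normal $\nu_i$ as $C(B_i)$, taking $\nu_i$ as the direction of the $z$-axis. Then, summing over the faces of $\Om^h$,
$$\frac{48}{(3\pi^2)^{3/2}}\,\lambda_1(\Om)^{3/2}|\Om|\ge\sum_iG(B_i).$$
\end{prop}

\begin{proof}
Let $f>0$ be the first eigenfunction, and let $\delta_i$ be the distance from the plane of the $i$-th face. For $h$ in the simplex $\{h_i\ge0,\ \sum h_i=1\}$, put
$$Q_i=\Big\{X\in\Om:\ \frac{h_i}{\delta_i(X)}>\frac{h_j}{\delta_j(X)}\ \ \forall j\ne i\Big\},\qquad e_i(h)=\int_{Q_i}\big(|\nabla f|^2-\lambda_1f^2\big).$$
The $e_i$ are continuous, their sum is zero, and $e_i=0$ when $h_i=0$. Since $\log f$ is concave \cite{BL}, we have $|\nabla f|/f\ge\log(\max f/f)/{\rm diam}\,\Om$, which tends to $+\infty$ at $\partial\Om$. Moreover $\delta_i=O(h_i)$ on $Q_i$. Hence there is $\eps>0$ such that $e_i>0$ whenever $0<h_i<\eps$.

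It follows that every $h$ belongs to the closed set $\{h_i\ge\eps,\ e_i\le0\}$ for some index $i$ in its support. By the Knaster--Kuratowski--Mazurkiewicz lemma, these sets have a common point $h$. For this $h$ we have $\mu(Q_i)\le\lambda_1(\Om)$ for all $i$. Along any direction in $C(B_i)$, the differences $\delta_j/h_j-\delta_i/h_i$ do not decrease. Thus $Q_i$ is a translate of a $B_i$-cell, and we conclude by adding the volumes.
\end{proof}

\begin{prop}\label{propG}
{\rm(i)} If $B$ contains triangles $B_1,\dots,B_k$ with disjoint interiors, all having a vertex at the origin, then $G(B)\ge\sum_jG(B_j)$.

{\rm(ii)} Let $L$ be an invertible linear map of norm at most $1$ which preserves $\{z<0\}$. If $L\,C(B')=C(B)$, then $G(B)\ge|\det L|\,G(B')$.
\end{prop}

\begin{proof}
(i) We may assume that all the $G(B_j)$ are positive. Complete the sectors spanned by the $B_j$ to the normal fan of a polygon circumscribed about the unit circle, and let $P_j$ be the vertex corresponding to $B_j$. Given a $B$-cell $Q$ and numbers $\gamma_j$, let $Q_j$ be the part of $Q$ where $\max_{i\le k}\big((x,y)\cdot P_i-\gamma_i\big)$ is attained only at $i=j$. The $\gamma_j$ can be chosen so that $|Q_j|=|Q|\,G(B_j)/\sum_iG(B_i)$, because power diagrams realize any prescribed masses \cite{AHA}. Each $Q_j$ is a $B_j$-cell, and $\mu(Q)\ge\min_j\mu(Q_j)$. This gives (i).

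(ii) If $Q$ is a $B$-cell, then $L^{-1}Q$ is a $B'$-cell, and $\mu(L^{-1}Q)\le\mu(Q)$.
\end{proof}

We turn to planar sets. For $u,v>0$, let $T_{u,v}$ be the triangle with vertices $(0,0)$, $(0,\sqrt u)$, $(\sqrt v,\sqrt u)$, and let $T=T_{1,1}$. The support function of $T$ is
$$H(\nu)=\max\{0,\ \nu_y,\ \nu_x+\nu_y\}.$$
We shrink a convex polygon $S$ in two ways. Its {\it inner parallel set} is $S_\tau=\{X:X+\tau T\subset S\}$, and its {\it truncation} is $S^\tau=S\cap\{y\le\max_Sy-\tau\}$. Let $m=m(S)\ge0$ be the length of the top side of $S$, that is, of the side with outer normal $(0,1)$. We also set
$$s=\sqrt{2|S|},\qquad t=\int_{\partial S}H(\nu),\qquad V=2\int_0^\infty|S_\tau|\,d\tau,\qquad\Delta=s^3-3V.$$
If $S$ is homothetic to $T$, then $m=s=t$ and $\Delta=0$.

\begin{prop}\label{parallel}
We have $\max\{m,s\}\le t$ and $3V\le s^4/t$; in particular $\Delta\ge0$. The rates of decrease at $\tau=0^+$ are as follows:
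\begin{center}
\begin{tabular}{|c|c|c|c|}\hline
 & $s^2$ & $t$ & $\Delta$\\ \hline
along $S_\tau$ & $2t$ & $\ge1$ & $\ge0$\\ \hline
along $S^\tau$ & $2m$ & $\ge1$ & $\ge3m(s-m)_+$\\ \hline
\end{tabular}
\end{center}
\end{prop}

\begin{proof}
By the symmetry of mixed areas, the smallest triangle positively homothetic to $T$ which contains $S$ is a translate of $tT$. This gives the first assertion and the column of $t$. The column of $s^2$ is immediate. By the Brunn--Minkowski inequality, $s(S_\tau)$ is concave while it is positive. Hence $s(S_\tau)\le(s-\tau t/s)_+$, and $3V\le s^4/t$.

Along $S_\tau$, the quantity $\Delta$ decreases at rate $3st-3s^2$. For the truncation, observe that $V$ is twice the volume of $\{(x,y,\sigma):\sigma\ge0,\ (x,y)+\sigma T\subset S\}$. Slice this set by the planes $y+\sigma=Y$. In the coordinates $(x,y)$, a slice is contained in $S$. In the coordinates $(x,\sigma)$, its area is at most half the squared length of the chord of $S$ at height $Y$, since that chord contains $[x,x+\sigma]$. So $V$ decreases at rate at most $\min\{s,m\}^2$, whereas $s^3$ decreases at rate $3sm$.
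\end{proof}

\section{Proofs}\label{proofs}

\subsection{A system of differential equations}

For $F>0$, let $\phi=\phi(F)\in(0,\pi/2)$ solve $\phi\tan\phi=F$, and consider the following functions of $F$:
$$q=\phi\cot\phi,\qquad n=F+q=\frac{2\phi}{\sin2\phi},\qquad\alpha=\frac{n-1}{n+1},\qquad M=\frac{n+1}{2q}-1 .$$
Differentiation gives $Fq'/q=-\alpha$ and $Fn'/n=M/(1+M)$. In particular $0<n'<1$.

\begin{lem}\label{elem}
The functions $\log q$ and $n$ are convex, and
\begin{equation}\label{eqelem}
\frac1{1+0.41F}\le q\le\frac3{3+F},\qquad 2qn\le n+1,\qquad M\le(n-1)+0.23\,(n-1)^2 .
\end{equation}
\end{lem}

\begin{proof}
With $\tau=(2\phi/\pi)^2$, the partial fraction expansions of $\tan$ and $1/\sin$ give
$$\frac1q=\sum_{k\ge0}A_k\tau^k,\quad A_k=\frac8{\pi^2}\sum_{j\ \rm odd}j^{-2k-2};\qquad n-1=\sum_{k\ge1}N_k\tau^k,\quad N_k=2\sum_{j\ge1}\frac{(-1)^{j-1}}{j^{2k}}.$$
Since $A_k\le1$, we get $q\ge1-\tau=1-4qF/\pi^2$, which gives the lower bound for $q$. The upper bound amounts to $\phi\cot\phi\le1-\phi^2/3$. The inequality $2qn\le n+1$ is Wilker's inequality $\phi\tan\phi+\sin^2\phi\ge2\phi^2$, see \cite{Wi}.

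Next, $1+M=\frac12(\sec^2\phi+\tan\phi/\phi)=\sum(k+1)A_k\tau^k$. Here $2A_1=N_1=\pi^2/6$, while $A_k\le0.812$ and $N_k\ge1.894$ for $k\ge2$. The coefficient of $\tau^k$ in $(n-1)^2$ is at least $2.7$ for $k=2$, and at least $6.22+3.58(k-3)$ for $k\ge3$. The bound for $M$ follows by comparing coefficients. It implies $M/(1+M)\le(n^2-1)/(2n)$, which says that $\alpha/F$ is nonincreasing. So $\log q$ is convex, and hence so is $n$.
\end{proof}

The next lemma and Lemma \ref{ode} are matched through the function
$$\eta(r):=r\,\min\{0.4+0.05\,r,\ 0.6\}.$$

\begin{lem}\label{speed}
Let $F,r>0$, $y>1$ and $0<\vartheta<1$. Assume either that $F\le\frac25r$, or that $F\le\frac83r$ and $y\,n(F)\le2+\frac83r$. Then
\begin{equation}\label{eqspeed}
\frac{y\,n(F)}{n(\vartheta F)}-\frac1\vartheta\le(y-1)\big(1+(1-\vartheta)\,\eta(r)\big).
\end{equation}
\end{lem}

\begin{proof}
Write $n=n(F)$, $M=M(F)$ and
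$$A=\frac{n-n(\vartheta F)}{(1-\vartheta)\,n(\vartheta F)},\qquad Z=\frac{yA-1/\vartheta}{y-1}.$$
We must show that $Z\le\eta(r)$. With $\phi=\phi(\vartheta F)$, we have $A\le F/n(\vartheta F)=\sin^2\phi/\vartheta$. Hence $Z\le A\le F$, which settles the first case.

In the second case put $L=\frac83r$. We have $y\sin^2\phi-1\le y(y-1)(1-\cos\phi)^2$, the difference being a square, and
$$\frac{(1-\cos\phi)^2}{\vartheta F}=\cos\phi\,(1-\cos\phi)\,\frac{\tan(\phi/2)}\phi\le\frac1{2\pi}.$$
Thus $Z\le yF/(2\pi)\le(2+L)/(2\pi)$, which is at most $\eta(r)$ for $r\ge3$.

Let $r\le3$, so that $L\le8$. The convexity of $n$ gives $A\le1/(\vartheta+1/M)$, and the Cauchy--Schwarz inequality gives $y/(\vartheta+1/M)\le1/\vartheta+(\sqrt y-1)^2M$. Therefore $Z\le\beta M$, where $\beta=(\sqrt y-1)/(\sqrt y+1)$. The maxima of $\beta/y$ and $\beta/y^2$ are attained at $\sqrt y=(1+\sqrt5)/2$ and $\sqrt y=(1+\sqrt{17})/4$, and are less than $0.091$ and $0.046$. By \eqref{eqelem},
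$$Z\le0.091\,W+0.0106\,W^2,\qquad\hbox{where}\quad W:=y(n-1)\le(L+2)\Big(1-\frac1{n(L)}\Big)\le L\,\frac{L+3}{L+2}.$$
Consequently $Z/L\le0.1122+0.0106\,L+0.0592/(L+2)$. This convex function is smaller than $\eta(r)/L=0.15+\frac9{1280}L$ at $L=0$ and at $L=8$, hence on $[0,8]$.
\end{proof}

Now fix $u,v>0$ and put $(R_0,R_1,R_2)=(v,u,1)$. Starting from $w_{-1}=0$, define $w_0,w_1,w_2$ by
\begin{equation}\label{system}
\frac{w_j'}{w_j}=\frac2{r+d_j},\qquad d_j:=w_j-w_{j-1}+R_jr^2,\qquad\lim_{r\to0^+}\frac{w_j(r)}r=j+1 .
\end{equation}
The equation for $w_j/r$ is of Briot--Bouquet type with negative exponent $-(j+1)/2$, so it has an analytic solution near $r=0$. One checks that $w_0(r)=r\,q(vr)$.

We shall use the following comparison principle. Suppose that $\underline w/w_j\to1$ at $0$, and that $\underline w$ satisfies \eqref{system} with ``$\le$'' wherever $\underline w>w_j$. Then $\underline w\le w_j$, because $\log(\underline w/w_j)$ decreases wherever it is positive.

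\begin{lem}\label{ode}
The $w_j$ exist and increase on $(0,\infty)$. With $J_j:=2w_j-rw_j'=w_j'd_j$, we have
$$d_1\ge r,\qquad w_1\le2r,\qquad d_2\ge r\,(1+\eta(r)),\qquad J_0\le r,\qquad J_1\le2r .$$
Moreover $J_0\ge0.24\,r$ when $vr\le16$.
\end{lem}

\begin{proof}
Since $rw_0'\le w_0$, the function $w_0+r-ur^2$ is a subsolution for $j=1$. So $d_1\ge r$, the solution $w_1$ is global, and $w_1'\le w_1/r\le2$. By the last inequalities, if $y=1+\eta$, then $w_1-r^2+ry$ is a subsolution for $j=2$ provided that
$$2+2ry-(1+y)(y+ry')\ge0 .$$
The left side equals $0.13\,r^2-0.0075\,r^4$ for $r<4$, and $0.48\,r^2-r$ for $r>4$. This proves the bound for $d_2$, and $w_2$ is global.

We have $J_0/r=2qn/(n+1)$, evaluated at $F=vr$. By \eqref{eqelem} this is at most $1$. It is at least $q\ge0.7$ for $F\le1$, and at least $2F/[(1+F)(1+0.41F)]\ge0.24$ for $1\le F\le16$. Finally, wherever $J_1>2r$,
$$\frac{J_1'}{J_1}=\frac{3d_1+J_0-J_1}{d_1(d_1+r)}<\frac{3d_1-r}{d_1(d_1+r)}\le\frac1r .$$
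Since $J_1/r\to2$ at $0$, this forces $J_1\le2r$.
\end{proof}

Set $\Lambda_j(t,p)=w_j(tp)/t^2$. Then
\begin{equation}\label{dLam}
\frac{\partial\Lambda_j}{\partial(1/t)}=\frac{J_j(tp)}t>0,
\end{equation}
and along a level line of $\Lambda_j$ we have
\begin{equation}\label{riccati}
\frac{dp}{dt}=\frac{d_j(tp)}{t^2}=\Lambda_j-\Lambda_{j-1}+R_jp^2 .
\end{equation}
The number $\Lambda_0(m,p)=\phi(vmp)^2/(vm^2)$ is the first eigenvalue of a Robin problem on an interval:
\begin{equation}\label{robin1}
\int_0^m\frac{f'^2}v+p\,f(m)^2\ge\Lambda_0(m,p)\int_0^mf^2 .
\end{equation}

\subsection{Cells associated with a right triangle}

In this subsection we assume that
\begin{equation}\label{range}
u+v\le\tfrac83\qquad\hbox{or}\qquad v\le\tfrac25 .
\end{equation}
We first raise \eqref{robin1} to dimension two.

\begin{prop}\label{slice}
Let $S$ be a convex polygon, and let $\rho,t_0>0$. Assume one of the following:
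$${\rm(a)}\ \ t\le t_0;\qquad\qquad{\rm(b)}\ \ s^2+\frac{2\,\eta(s\rho)}{3s}\,\Delta\le t_0^2\quad\hbox{and}\quad t_0\rho\le6 .$$
Then, for all $f\in H^1(S)$,
$$\int_S\Big(\frac{f_x^2}v+\frac{f_y^2}u\Big)+\rho\int_{\partial S}H(\nu)f^2\ge\Lambda_1(t_0,\rho)\int_Sf^2 .$$
\end{prop}

\begin{proof}
{\it $\bullet$ Step 1: a minimal counterexample.} Let $\Lambda=\Lambda_1(t_0,\rho)$. Define $\bar t=\bar t(p)$ by $\Lambda_1(\bar t,p)=\Lambda$, so that $\bar t$ increases from $0$ to $t_0$ on $[0,\rho]$. Fix the constant $\gamma=2\eta(s\rho)/(3s\rho)\le0.4$, computed for $S$.

Consider pairs $(P,p)$, where $p\in[0,\rho]$ and $P\subset S$ is a convex polygon whose normals are among those of $S$ and $T$. From now on $m,s,t,\Delta$ refer to $P$. We call the pair {\it admissible} if
\begin{equation}\label{adm}
t\le\bar t(p)\quad\hbox{in case (a)},\qquad\qquad s^2+\gamma p\Delta\le\bar t(p)^2\quad\hbox{in case (b)}.
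\end{equation}
The pair $(S,\rho)$ is admissible. If the statement fails, there are $\Lambda'<\Lambda$ and a smooth positive $f$ on $\overline S$ such that $\EE(S,\rho)<0$, where
$$\EE(P,p):=\int_Pe+p\,I(P),\qquad e:=\frac{f_x^2}v+\frac{f_y^2}u-\Lambda'f^2,\qquad I(P):=\int_{\partial P}H(\nu)f^2 .$$
The area of $P$ is bounded below when $\EE(P,p)\le\EE(S,\rho)$. By compactness, $\EE$ has a minimum among admissible pairs, attained at some $(P,p)$ with $|P|>0$, and hence $p>0$. We shall deform this pair so as to decrease $\EE$.

\step{Step 2: variation of the energy.} Let $\Gamma$ be the top side of $P$, possibly reduced to a point. Let $X_1$ be its right endpoint, and $\Gamma'=\partial P\setminus\Gamma$. Put
$$E=\Lambda+(u+v)p^2,\qquad D(\sigma)=\Lambda+up^2-\Lambda_0(\sigma,p).$$
The function $D$ is increasing and less than $E$. By \eqref{riccati} and Lemma \ref{ode},
\begin{equation}\label{Dbar}
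\bar t\,'(p)=1/D(\bar t),\qquad\delta:=\bar t\,D(\bar t)/p\ge1 .
\end{equation}

Since $H(\nu)\ge\nu_y+(\nu_x)_+$, the divergence theorem on $P\setminus P^\tau$ shows that $\EE(P^\tau,p)$ decreases at rate at least
$$K:=\int_\Gamma(e+2pff_y)+p\,f(X_1)^2 .$$
If $m=0$, then $K>0$. If $m>0$, then \eqref{robin1} gives $K>-D(m)\int_\Gamma f^2$. Truncation preserves admissibility by Proposition \ref{parallel}. Hence minimality forces $m>0$ and $D(m)>0$.

For each side in $\Gamma'$, choose a vertex $Y$ of $T$ with $Y\cdot\nu=H(\nu)$. The corresponding side of $P_\tau$ is contained in the translate of that side by $-\tau Y$. The top side of $P_\tau$ is contained in both $\Gamma-\tau(0,1)$ and $\Gamma-\tau(1,1)$. Therefore $\EE(P_\tau,p)$ decreases at rate at least
$$K+\int_{\Gamma'}H(\nu)\,(e+2pf\,Y\cdot\nabla f)\ge K-E\int_{\Gamma'}H(\nu)f^2 .$$
Let $\beta(\sigma)=1/D(\sigma)-1/E$, and consider the deformation
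\begin{equation}\label{flow}
\tau\mapsto\Big(\big(P_{\tau/E}\big)^{\beta(m)\tau},\ p-(1-\eps)\tau\Big).
\end{equation}
Along it, $\EE$ decreases at rate at least $K/D(m)+\int_\Gamma f^2-\eps I(P)$. This is positive for small $\eps>0$.

To reach a contradiction, we show that \eqref{flow} is admissible for small $\tau$. We may assume that equality holds in \eqref{adm}. It suffices to show that, for $\eps=0$, the left side of \eqref{adm} decreases at least as fast as the right side. Indeed, for $\eps>0$ it then decreases strictly faster.

\step{Step 3: admissibility.} In case (a), $t$ decreases at rate at least $1/D(m)\ge1/D(\bar t)$, because $m\le t=\bar t$. In case (b), by Proposition \ref{parallel}, we must prove that
\begin{equation}\label{need}
\frac{2t}E+2m\,\beta(m)\Big(1+\frac32\gamma p\,(s-m)_+\Big)+\frac{\bar t^{\,2}-s^2}p\ge\frac{2\bar t}{D(\bar t)} .
\end{equation}
Let $\sigma=\max\{m,s\}$. We claim that the first two terms add up to at least $2\sigma/D(\sigma)$. This is clear if $m\ge s$. If $m<s$, set
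$$r=sp,\qquad F=vr,\qquad\vartheta=m/s,\qquad y=\frac{Es}{p\,n(F)}.$$
From the identity $E-D(m)=p\,n(vmp)/m$, and the same identity at $s$, we get
$$\frac1{E\beta(s)}=y-1,\qquad\frac1{E\vartheta\beta(m)}=\frac{y\,n(F)}{n(\vartheta F)}-\frac1\vartheta .$$
Since $\Lambda\le2p/\bar t\le2p/s$, we have $y\,n(F)\le2+(u+v)r$. By \eqref{range}, Lemma \ref{speed} applies and gives
$$s\beta(s)\le m\beta(m)\big(1+(1-\vartheta)\eta(r)\big).$$
As $\eta(r)/r$ is nondecreasing, $\eta(r)\le\frac32\gamma r$. The claim follows.

If $\sigma\ge\bar t$, then \eqref{dLam}, $J_0\le r$ and \eqref{Dbar} give $D(\sigma)-D(\bar t)\le p\,(1/\bar t-1/\sigma)\le D(\bar t)(\sigma/\bar t-1)$. Thus \eqref{need} holds.

If $\sigma=\kappa\bar t$ with $\kappa<1$, we use $v\bar tp\le16$ to get $D(\bar t)-D(\sigma)\ge0.24\,p\,(1/\sigma-1/\bar t)$. After multiplication by $D(\bar t)/\bar t$, the left side of \eqref{need} is then at least
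$$2\kappa+\frac{0.48(1-\kappa)}\delta+\delta(1-\kappa^2)=2+(1-\kappa)\Big[\frac{0.48}\delta+\delta(1+\kappa)-2\Big].$$
Since $\Delta\le s^3$, we have $\bar t^{\,2}\le s^2(1+\gamma ps)\le3.4\,s^2$, so $\kappa\ge0.54$. As $\delta\ge1$, the bracket is positive, and \eqref{need} is proved.
\end{proof}

We can now pass to dimension three. Define
$$\Psi(u,v):=\Big(\frac{4\,w_2(\infty)}{3\pi^2}\Big)^{3/2}.$$

\begin{prop}\label{flag}
Under assumption \eqref{range}, $G(T_{u,v})\ge\sqrt{uv}\,\Psi(u,v)$.
\end{prop}

\begin{proof}
Rescale $x$ and $y$, so that $T_{u,v}$ becomes $T$. For a $T$-cell $Q$, let $\ell(z)^3$ be six times the volume of the part of $Q$ below height $z$. It is enough to show that, if $0<\lambda\,\ell(0)^2<w_2(\infty)$, then
\begin{equation}\label{goal}
\int_Q\Big(\frac{f_x^2}v+\frac{f_y^2}u+f_z^2\Big)\ge\lambda\int_Qf^2
\end{equation}
for every smooth $f$ vanishing on $\{z=0\}$.

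Define $\rho=\rho(z)$ by $\Lambda_2(\ell,\rho)=\lambda$. This function is bounded and absolutely continuous, and it vanishes at the lowest level of $Q$. Let $S=S(z)$ be the slice of $Q$ at height $z$. Since $Q$ is a $T$-cell, each side of $S$ moves outwards with speed at least $H(\nu)$ as $z$ increases. Integrating $f_z^2\ge-2\rho ff_z-\rho^2f^2$ by parts, we obtain
\begin{equation}\label{parts}
\int_Qf_z^2\ge\int\Big[(\rho'-\rho^2)\int_Sf^2+\rho\int_{\partial S}H(\nu)f^2\Big]dz .
\end{equation}

Fix $z$, and put $\theta=\ell'=s^2/\ell^2$, $r=\ell\rho$ and $\eta=\eta(r)$. Since $S(z-\tau)\subset S_\tau$, we have $\ell^3\le3V$. By Proposition \ref{parallel},
$$\theta\ge1,\qquad t\le\theta^2\ell,\qquad\Delta\le\ell^3(\theta^{3/2}-1).$$
We claim that Proposition \ref{slice} applies with some $t_0\ge\ell$ satisfying
\begin{equation}\label{t0}
1-\frac\ell{t_0}\le\frac{1+\eta}2\,(\theta-1).
\end{equation}

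If $r\theta^2\ge6$, take $t_0=\theta^2\ell$, so that (a) holds. Then \eqref{t0} reduces to $\eta\theta^2+(\theta-1)^2\ge3$. This is true because $\eta\theta^2\ge\min\{2.4+1.8/\theta^2,\ 3.6\}$.

If $r\theta^2<6$, take $t_0=\ell\min\{\theta^2,\ 1+\frac{1+\eta}2(\theta-1)\}$. Then \eqref{t0} holds and $t_0\rho\le6$. If the minimum is $\theta^2$, we have (a). Otherwise we have (b), since $\eta(s\rho)\le\theta\eta$ and so
$$\frac1{\ell^2}\Big(s^2+\frac{2\eta(s\rho)}{3s}\Delta\Big)\le\theta+\frac23\eta\,(\theta^2-\sqrt\theta)\le1+(1+\eta)(\theta-1)+\frac34\eta\,(\theta-1)^2\le\frac{t_0^2}{\ell^2}.$$

Finally, by \eqref{riccati}, \eqref{dLam}, Lemma \ref{ode} and \eqref{t0},
\begin{align*}
\rho'-\rho^2+\Lambda_1(t_0,\rho)-\lambda&=(\theta-1)\frac{d_2(r)}{\ell^2}-\big(\Lambda_1(\ell,\rho)-\Lambda_1(t_0,\rho)\big)\\
&\ge\frac r{\ell^2}\Big[(\theta-1)(1+\eta)-2\Big(1-\frac\ell{t_0}\Big)\Big]\ge0 .
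\end{align*}
Together with \eqref{parts} and Proposition \ref{slice}, this gives \eqref{goal}.
\end{proof}

\subsection{Lower bounds for $\Psi$}

For $u=v=1$ the solution of \eqref{system} is $w_j=(j+1)\phi(r)^2$, so $\Psi(1,1)=1$. We need bounds which are exact to first order at this point. Put
$$\sigma_1=u-1,\quad\sigma_2=v-1,\qquad c_1=\frac12-\frac3{\pi^2}\approx0.196036,\quad c_2=\frac12-\frac9{2\pi^2}\approx0.044055,$$
and $\sigma=c_1\sigma_1+c_2\sigma_2$.

\begin{prop}\label{Psi}
Let $u>0$ and $0<v\le3$.
\begin{itemize}
\item[\rm(i)] If $\sigma_1\ge0$ and $-3\sigma_1\le\sigma_2\le\sigma_1$, then $\Psi\ge1/(1+\sigma)$.
\item[\rm(ii)] If $\sigma_1(3\sigma_1+\sigma_2)\ge0$, then $\Psi\ge(1+\frac23\sigma)^{-3/2}$.
\item[\rm(iii)] If $\sigma_1(3\sigma_1+\sigma_2)<0$, then $\Psi\ge1-\sigma-0.00016\,\sigma_2^2$.
\end{itemize}
\end{prop}

\begin{proof}
{\it $\bullet$ Step 1: the linearized system.} We take $\phi=\phi(r)$ as the variable, and set
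$$w_j=(j+1)\phi^2k_j,\qquad\zeta=\phi+\sin\phi\cos\phi,\qquad\kappa=\frac{\phi\cos^2\phi}\zeta\le\frac12 .$$
A dot denotes $\zeta\,d/d\zeta$; thus $\frac\phi2\,df/d\phi=\kappa\dot f$. The system becomes
\begin{equation}\label{ksys}
1+\kappa\frac{\dot k_j}{k_j}=\frac1{1+\kappa Y_j},\qquad Y_j=(j+1)k_j-jk_{j-1}-1+(R_j-1)\tan^2\phi,
\end{equation}
with $k_j=1$ at $\zeta=0$. Also, $\Psi$ is the limit of $k_2^{3/2}$ as $\zeta\to\pi/2$. With $\alpha=\alpha(r)$ and $y_0=\alpha\sigma_2$, Lemma \ref{elem} gives
$$k_0=q(vr)/q(r)\ge e^{-y_0}.$$

Since $d\phi/d\zeta=\frac12\sec^2\phi$, the odd function $\phi(\zeta)$ is absolutely monotone on $[0,\pi/2)$. Hence, with coefficients $a_i\ge0$,
$$\alpha=\frac{2\phi}\zeta-1=\sum_{i\ge1}a_i\zeta^{2i},\qquad\tan^2\phi=\sum_{i\ge1}(2i+1)a_i\zeta^{2i}.$$
Define
$$g_2=\sum_{i\ge1}\frac{a_i\zeta^{2i}}{2i+2},\qquad g_1=\alpha-g_2,\qquad y=\sigma_1g_1+\sigma_2g_2,\qquad X=\kappa\dot y .$$
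Then $\dot y+2y=y_0+\sigma_1\tan^2\phi$. Moreover $\kappa\dot\alpha=(1-2\kappa)\phi/\zeta\ge\alpha$, where the last step is Wilker's inequality again. Since $\sigma_1,\sigma_2>-1$, we have
\begin{equation}\label{Xlow}
y\ge-\alpha\ge-1,\qquad X\ge-\kappa\dot\alpha\ge-(1-2\kappa).
\end{equation}

Recall that a quotient of power series with nonnegative coefficients is nondecreasing if the ratios of the coefficients are. In case (i) this applies to $y/\alpha$, and so $X\ge y\ge0$. In particular $\kappa\dot g_1\ge g_1$. It also applies to $g_1/g_2$. Hence, in all cases,
\begin{equation}\label{split}
y=\vartheta_1X+\vartheta_2y_0,\qquad\vartheta_1=\frac{g_1}{\kappa\dot g_1}\in[0,1],\qquad\vartheta_2=\frac1\alpha\Big(g_2-\frac{g_1\dot g_2}{\dot g_1}\Big)\in\Big[0,\frac14\Big].
\end{equation}

\step{Step 2: bounds for $k_1$.} We claim that $k_1\ge e^{-y}$. Let $\Phi(\tau)=e^{-\tau}-1+\tau$. Substituting $e^{-y}$ for $k_1$ gives $\kappa Y_1\le X+\kappa\,(2\Phi(y)-\Phi(y_0))$. By \eqref{split} and convexity, $\Phi(y)\le\frac34\Phi(\frac43X)+\frac14\Phi(y_0)$. So the comparison principle applies if
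$$\tfrac32\,\kappa\,(1-X)\,\Phi(\tfrac43X)\le X^2\qquad\hbox{whenever }X<1;$$
there is nothing to check for $X\ge1$. For $X\ge0$ this follows from $\Phi(\tau)\le\tau^2/2$. For $X<0$ we have $2\kappa\le1-|X|$ by \eqref{Xlow}, and $\Phi(\frac43X)\le\frac89X^2/(1-\frac49|X|)$. It remains to observe that $\frac23(1-X^2)\le1-\frac49|X|$.

In case (i) we also have $k_1\ge(1+y/3)^{-3}$. Indeed, substituting this function gives $\kappa Y_1\le X+\frac23y^2$. The required differential inequality then follows from
$$\tfrac13Xy+\tfrac23y^2+\tfrac29y^3\le X^2+\tfrac23Xy^2,$$
which holds since $X\ge y\ge0$. As $y\ge-1$, these two bounds imply
\begin{equation}\label{k1}
k_1\ge1-\frac y{1+\gamma y},\qquad\hbox{with $\gamma=\frac25$ in all cases, and with $\gamma=\frac23$ in case (i).}
\end{equation}

\step{Step 3: bounds for $k_2$.} From \eqref{ksys} and $1/(1+\tau)\ge1-\tau$ we get
\begin{equation}\label{logistic}
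\dot k_2/k_2\ge1+2k_1-3k_2 .
\end{equation}
As before, a positive function which starts from $1$ and satisfies the reverse inequality is a lower bound for $k_2$.

Write $\langle g\rangle=3\zeta^{-3}\int_0^\zeta g\,\zeta^2d\zeta$ and $x=\langle y\rangle$, so that $\dot x=3(y-x)$. At $\zeta=\pi/2$, direct integration gives $\langle\alpha\rangle=1-\frac{15}{2\pi^2}$ and $g_2=\frac12-\frac4{\pi^2}$. Since $\langle g_2\rangle=3g_2-\langle\alpha\rangle$, the final values of $\langle g_1\rangle$, $\langle g_2\rangle$ and $x$ are $c_1$, $c_2$ and $\sigma$. We decompose
$$y=y_1+y_2,\qquad y_1=\sigma_1(g_1-3g_2),\qquad y_2=(3\sigma_1+\sigma_2)\,g_2,$$
and note that $g_1-3g_2$ and $g_2$ have nonnegative coefficients.

In cases (i) and (ii) all the coefficients of $y$ have the same sign, so $y=\varrho x$ with $\varrho\ge5/3$. By \eqref{k1}, the function $(1+\beta x)/(1+(\beta+\frac23)x)$ is a subsolution of \eqref{logistic} provided that
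$$\gamma\varrho^2-(2\beta+\tfrac23)\varrho+\beta\ge\beta\,(\beta+\tfrac23-\gamma)\,\varrho x .$$
This holds for $\beta=0$ and $\gamma=\frac25$, which proves (ii). In case (i), $x$ increases from $0$ to $\sigma$, and the condition holds for $\beta=\frac16$ and $\gamma=\frac23$ as long as $x\le7.6$. A comparison of logarithmic derivatives shows that $\big(\frac{6+\sigma}{6+5\sigma}\big)^{3/2}\ge\frac1{1+\sigma}$, so (i) holds if $\sigma\le7.6$. For larger $\sigma$ it follows from $k_2\ge1/3$, a direct consequence of \eqref{logistic}.

In case (iii) we have $|\sigma_1|<|\sigma_2|/3$. The functions $z_i=-\frac23\langle y_i\rangle$ have opposite signs and modulus less than $1$, and $z_i\dot z_i\ge0$. Using $k_1\ge1-y$, we find
$$\frac{\dot z_1}{1+z_1}+\frac{\dot z_2}{1+z_2}\le\dot z_1+\dot z_2-3z_1z_2\le1+2k_1-3(1+z_1)(1+z_2).$$
Thus $k_2\ge(1+z_1)(1+z_2)$, and
$$\Psi\ge1-\sigma-\tfrac23\,c_2\,(c_1-3c_2)\,|\sigma_1(3\sigma_1+\sigma_2)|.$$
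Since $|\sigma_1(3\sigma_1+\sigma_2)|\le\sigma_2^2/12$, this gives (iii).
\end{proof}

\subsection{Proof of Theorem \ref{cells}}

Let $U$ be a triangle with vertices $(0,0)$, $(\tau_1,\sqrt u)$, $(\tau_2,\sqrt u)$, where $\tau_1<\tau_2$, and let $\psi(U)$ be its angle at the origin. In polar coordinates one finds
\begin{equation}\label{line}
\LL(U):=a\,\omega(U)-b\,\psi(U)=\sqrt u\int_{\tau_1}^{\tau_2}\chi(u+\tau^2)\,d\tau,
\end{equation}
where
$$\chi(\xi)=\frac{a-b-a/R}\xi,\qquad R=\sqrt{1+\xi}.$$

\step{Step 1: the function $\chi$.} We have
$$\Theta(\xi):=\xi^3\chi''(\xi)=2(a-b)-a\,\frac{15R^4-10R^2+3}{4R^5},\qquad\Theta'(\xi)=\frac{15a\,\xi^2}{8R^7}.$$
With $\kappa_0=\frac58a\,(1.71)^{-7}\approx0.07696$, the function $\Theta-\kappa_0\xi^3$ is largest at $R=1.71$. There $\Theta\approx0.5434$ and $\kappa_0\xi^3\approx0.5482$. Moreover $\Theta$ is increasing and $\Theta(5/4)\approx-0.0553$. Therefore
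\begin{equation}\label{chi}
\chi''\le0.077\ \hbox{ on }(0,\infty),\qquad\chi''<0\ \hbox{ on }(0,\tfrac54],\qquad\chi''\ge-0.024\ \hbox{ on }[\tfrac43,\infty).
\end{equation}

\step{Step 2: a bound for all triangles.} We show that
\begin{equation}\label{thin}
\LL(U)-G(U)\le\frac{\sqrt u}{20}\int_{\tau_1}^{\tau_2}(3.1-u-\tau^2)_+\,d\tau .
\end{equation}
Let $\sigma(\xi)=c_1(\xi-1)-c_2$. Set $\Psi_0(\xi)=1-\sigma(\xi)-0.0002$ for $\xi\le4/3$, and $\Psi_0(\xi)=1/(1+\sigma(\xi))$ for $\xi>4/3$. By Proposition \ref{Psi}, $\Psi_0(\xi)$ is at most the lower limit of $\Psi$ at the point $(\xi,0)$.

Cut $U$ into thin triangles with a vertex at the origin. In each of them inscribe a right triangle with the same angle at the origin, filling all but a vanishing fraction of its area. Propositions \ref{propG}(i) and \ref{flag} give, in the limit,
$$G(U)\ge\sqrt u\int_{\tau_1}^{\tau_2}\Psi_0(u+\tau^2)\,d\tau .$$
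So it suffices to prove that $g(\xi):=\frac1{20}(3.1-\xi)_++\Psi_0(\xi)-\chi(\xi)$ is nonnegative.

On $(0,4/3]$, we use $g(5/4)\approx0.0045$ and $g'(5/4)\approx-0.0037$. By \eqref{chi}, $g$ is convex on $(0,5/4]$ and $g''\ge-0.077$ on $[5/4,4/3]$. Hence $g>0.003$.

On $(4/3,3.1]$ we have $g''\le0.1$. Thus $g\ge0$ on a subinterval $[\xi_1,\xi_2]$ as soon as $\sqrt{g(\xi_1)}+\sqrt{g(\xi_2)}\ge(\xi_2-\xi_1)/\sqrt{20}$. This holds between consecutive points of the following table.
\begin{center}
\begin{tabular}{|c|c|c|c|c|}\hline
$\xi$ & $4/3^+$ & $2$ & $8/3$ & $3.1$\\ \hline
$g(\xi)\ge$ & $0.0048$ & $0.0111$ & $0.0085$ & $0.0010$\\ \hline
\end{tabular}
\end{center}

For $\xi\ge3.1$, put $z=1/R\le0.494$. Expanding, we get
$$(1-z^2)\big[(1+\sigma(\xi))\chi(\xi)-1\big]\le-0.0465+z\,(-1.0320+3.7424\,z-2.9686\,z^2).$$
The quadratic factor increases on $[0,0.494]$ and stays below $0.093$, so the right side is negative. This proves \eqref{thin}.

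In particular, if $\tau_1\ge0$ or $\tau_2\le0$, then
\begin{equation}\label{obtuse}
\LL(U)-G(U)\le\frac{\sqrt u\,(3.1-u)_+^{3/2}}{30}\le\begin{cases}0.105<2c&\hbox{for all }u,\\0.055<c&\hbox{for }u\ge2 .\end{cases}
\end{equation}

\step{Step 3: the sharp bound for right triangles.} We show that, for all $u,v>0$,
\begin{equation}\label{right}
G(T_{u,v})\ge\LL(T_{u,v})-c,\qquad\hbox{with strict inequality unless }u=v=1 .
\end{equation}
By \eqref{obtuse} we may assume $u<2$.

Suppose first that $u+v\le8/3$. We have $\LL(T_{u,v})=\sqrt{uv}\,\bar\chi(u,v)$, where $\bar\chi(u,v)=\int_0^1\chi(u+v\tau^2)\,d\tau$. For this triangle $\tan\psi=\sqrt{v/u}$ and $\omega=\psi-\arcsin(\sin\psi/\sqrt{1+u})$. From these formulae and \eqref{abc}, at $(1,1)$ we find
$$\bar\chi=1+c,\qquad\bar\chi_u=-c_1-c/2,\qquad\bar\chi_v=-c_2-c/2 .$$
These three relations dictate the choice of $a,b,c$. By \eqref{chi},
\begin{equation}\label{q1}
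\bar\chi\le1+c-\sigma-\frac c2(\sigma_1+\sigma_2)+0.0385\Big(\sigma_1^2+\frac23\sigma_1\sigma_2+\frac15\sigma_2^2\Big).
\end{equation}
With $m=(u+v)/2\le4/3$, we have $(uv)^{-1/2}\ge1/m+(u-v)^2/(8m^3)$. Hence
\begin{equation}\label{q2}
\frac1{\sqrt{uv}}\ge1-\frac{\sigma_1+\sigma_2}2+\frac3{16}(\sigma_1+\sigma_2)^2+\frac{27}{512}(\sigma_1-\sigma_2)^2 .
\end{equation}
Furthermore, Proposition \ref{Psi} gives
\begin{equation}\label{q3}
\Psi\ge1-\sigma+0.78\,\sigma^2-0.0017\,\sigma_2^2 .
\end{equation}
Indeed, in case (i) we have $\sigma\le0.19$. In the rest of case (ii) we have $\sigma\le0.081$ and $\Psi\ge1-\sigma+\frac56\sigma^2-\frac{35}{54}\sigma^3$. In case (iii) we have $|\sigma|\le c_2|\sigma_2|$.

Combining \eqref{q1}--\eqref{q3} with Proposition \ref{flag}, we see that the constant and linear terms cancel, and
\begin{equation}\label{margin}
\frac{G(T_{u,v})-\LL(T_{u,v})+c}{\sqrt{uv}}\ge0.0066\,\sigma_1^2+0.0048\,\sigma_1\sigma_2+0.0072\,\sigma_2^2 .
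\end{equation}
This quadratic form is positive definite, so \eqref{right} holds.

Suppose next that $u+v>8/3$. Put $v_0=8/3-u=1+z$, so that $z>-1/3$. Split $T_{u,v}$ into $T_{u,v_0}$ and a second triangle $U$. By \eqref{margin} and \eqref{thin} respectively,
\begin{align*}
G(T_{u,v_0})-\LL(T_{u,v_0})+c&\ge\sqrt{\frac u{v_0}}\;\frac{44-40z+51z^2+135z^3}{15000}\ge0.0024\sqrt{\frac u{v_0}}\,,\\
\LL(U)-G(U)&\le\sqrt{\frac u{v_0}}\;\frac1{80}\Big(\frac{13}{30}\Big)^2\le0.00235\sqrt{\frac u{v_0}}\,.
\end{align*}
Proposition \ref{propG}(i) now gives \eqref{right} with strict inequality.

\step{Step 4: polygons containing the origin.} Assume that $0\in\overline B$, and join the origin to the vertices of $B$. Each resulting nondegenerate triangle $U$ satisfies $G(U)\ge\LL(U)-2c$. If the foot of its altitude from the origin is interior to the opposite side, this follows by splitting $U$ along that altitude and using \eqref{right} twice. Otherwise it follows from \eqref{obtuse}, with strict inequality.

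If the origin is interior to $B$, summation gives \eqref{eqcells}. Equality requires all the right triangles to be congruent to $T$, so that $B$ is a centered square of side $2$. If $0\in\partial B$, the angles $\psi(U)$ add up to at most $\pi$, and we get the stronger bound
\begin{equation}\label{half}
G(B)\ge a\,\omega(B)-\pi b-2ck .
\end{equation}

\step{Step 5: the remaining polygons.} After a rotation, the point of $\overline B$ nearest to the origin is $(0,\tan\theta)$, with $0<\theta<\pi/2$. Put $\delta=\pi/4-\theta/2$ and
$$L(x,y,z)=\Big(x,\ \frac{y+z\sin\theta}{\sqrt{1+\sin\theta}},\ \frac{z\cos\theta}{\sqrt{1+\sin\theta}}\Big).$$
This map has norm $1$ and determinant $\tan\delta$. Moreover $C(B)=L\,C(B')$, where $B'$ has $k$ sides and $0\in\partial B'$.

The map $L$ sends the wedge $\{y,z\ge0\}$, which contains $C(B')$ and has solid angle $\pi$, onto a wedge of solid angle $4\delta$. The induced map of the unit sphere has Jacobian $\det L/|Le|^3\ge\tan\delta$ at each point $e$. Applying this to the complement of $C(B')$ in the wedge, we get $4\delta-\omega(B)\ge(\pi-\omega(B'))\tan\delta$. By Proposition \ref{propG}(ii) and \eqref{half},
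$$G(B)\ge a\,\omega(B)-2ck-\big[4a\delta-\pi(a-b)\tan\delta\big].$$
Since $\tan\delta\ge\delta+\delta^3/3$, the bracket is at most $5.79\,\delta-5.09\,\delta^3<2.4<2\pi b$. Thus \eqref{eqcells} holds with strict inequality. \qed

\subsection{Proof of Theorems \ref{cube} and \ref{allN}}

Let $\Om\in\PP_N$, and let $\Om^h$ be given by Proposition \ref{partition}. It has $N'\le N$ faces and, by Euler's formula, at most $3N'-6$ edges. The solid angles $\omega(B_i)$ add up to $4\pi$, and each edge belongs to two faces. By Theorem \ref{cells} and \eqref{abc},
$$\frac{48}{(3\pi^2)^{3/2}}\,\lambda_1(\Om)^{3/2}|\Om|\ge4\pi a-2\pi bN-4c\,(3N-6)=48+(6-N)(2\pi b+12c).$$
Since $2\pi b+12c=48(\frac1\pi-\frac14)$, this is \eqref{eqN}.

If equality holds, then $N'=N$ and every $B_i$ is a centered square of side $2$, whose solid angle is $2\pi/3$. So $N=6$ and $\Om^h$ is a cube. As $\Om$ has the same normals, it is a rectangular box, say with edges $l_1,l_2,l_3$. Then
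$$\lambda_1(\Om)\,|\Om|^{2/3}=\pi^2\,(l_1^{-2}+l_2^{-2}+l_3^{-2})\,(l_1l_2l_3)^{2/3},$$
which equals $3\pi^2$ if and only if $l_1=l_2=l_3$. \qed

\section{Some open problems}\label{open}

{\em Other numbers of faces.} Inequality \eqref{eqN} is attained only for $N=6$. The natural next case of \eqref{problem} is the regular dodecahedron. Section \ref{geom} applies to it unchanged. However, our slicing is exact for the cube because its eigenfunction is a product, and a substitute for this fact would be needed.

\smallskip
{\em Torsion.} Does the cube maximize the torsional rigidity, or the $p$-torsion, in $\PP_6$ at fixed volume? The obstacle is again the lack of a product structure.

\smallskip
{\em Higher dimensions.} Does the cube minimize $\lambda_1$ among convex polytopes in $\R^n$ with a given volume and at most $2n$ facets? System \eqref{system} extends to every dimension and remains exact for the cube, but Euler's formula no longer controls the number of cones in the decomposition.

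\end{document}
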